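\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand\Fq{\mathbf F_q}
\newcommand\Ql{\bar{\mathbf Q}_l}
\newcommand\DD{\mathcal D}
\newcommand\ZC{\mathcal C}
\newcommand\CE{\mathcal E}
\newcommand\CK{\mathcal K}
\newcommand\CL{\mathcal L}
\newcommand\CM{\mathcal M}
\newcommand\CO{\mathcal O}
\newcommand\CP{\mathcal P}
\newcommand\CQ{\mathcal Q}
\newcommand\CS{\mathcal S}
\newcommand\Bc{\mathbf c}
\newcommand\wh{\widehat}
\newcommand\wt{\widetilde}
\newcommand\iv{^{-1}}
\newcommand\vf{\varphi}
\newcommand\Ch{\operatorname{Ch}}
\newcommand\Res{\operatorname{Res}}
\newcommand\Irr{\operatorname{Irr}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\sgn{\operatorname{sgn}}
\newcommand\pr{\operatorname{pr}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand\para{\par\medskip\refstepcounter{thm}\textbf{\thethm.} }
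\newcommand\rem{\par\medskip\noindent\refstepcounter{thm}\textbf{Remark \thethm.} }
\newcommand\fact[1]{\par\smallskip\noindent(#1)\ }
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}
\title{Character sheaves on spherical varieties over a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a connected spherical subgroup of a connected reductive group $G$ over $\Fq$, for example a symmetric subgroup. Ginzburg's construction gives character sheaves on $H\backslash G/H$. We prove, for every $q$, that the characteristic functions of the $F$-stable character sheaves form a basis of the Hecke algebra of $(G^F,H^F)$. This basis is compatible with Lusztig series, and it is block triangular with respect to the spherical functions, the blocks being indexed by two-sided cells. The same holds for any $G\times G$-variety with finitely many Borel orbits. No classification is used.
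\end{abstract}
\maketitle

\begin{center}{\sc Introduction}\end{center}
\medskip
\setcounter{section}{-1}

Let $G$ be a connected reductive group over $\Fq$ with Frobenius map $F$. Let $H$ be a connected $F$-stable spherical subgroup, such as the identity component of the fixed point group of an involution. The $H^F$-bi-invariant functions on $G^F$ form the Hecke algebra of the pair. It is a product of matrix algebras of size $m(\pi)=\dim\pi^{H^F}$, for $\pi\in\Irr G^F$, and the functions in the factor attached to $\pi$ are the spherical functions of $\pi$.

For $G=H\times H$ these are the irreducible characters of $H^F$, and they are governed by Lusztig's character sheaves [L3]. Ginzburg [Gi] extended the notion of character sheaf to symmetric spaces, and Grojnowski [Gr] developed induction, restriction and cells in that setting. The definition makes sense for any spherical $H$. The basic problem of this program is to decide whether the characteristic functions of these sheaves form a basis of the Hecke algebra, and to relate them to the spherical functions.

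As far as we know, this has been done only for particular spaces, after a detailed study of the sheaves on each of them. The group case is due to Lusztig [L3], [L6], who also treated disconnected groups and parabolic character sheaves. For $GL_{2n}/Sp_{2n}$ see [BKS], [Gr], and for $G(\mathbf F_{q^2})/G(\Fq)$ see [H]. Shoji and Sorlin [SS2], [SS3] obtained a basis for the exotic symmetric space, for large odd $q$, and answered Lusztig's question for $GL(V)\times V$ (cf. [FGT]). For general symmetric or spherical spaces, the results closest to ours concern multiplicities: Lusztig's formula for Deligne--Lusztig characters [L5], and the bounds of Aizenbud and Avni [AA].

In this paper we solve the problem for all spherical subgroups, with no restriction on $q$, on the characteristic, or on the centre of $G$. We allow a twist by a character of $H^F$, and we work with any $G\times G$-variety $Y$ having finitely many Borel orbits. Theorem 4.1 says that the characteristic functions of the $F$-stable character sheaves form a basis of the invariant functions, compatible with Lusztig series. Theorem 5.4 and Corollary 5.5 say that this basis is block triangular with respect to the spherical functions. In particular, the sum of the $m(\pi)^2$ over a family of characters is the number of $F$-stable character sheaves in the corresponding cell. We do not compute the diagonal blocks.

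The strategy has a parallel in [SS3]. There a sheaf of Ginzburg type is controlled through its restriction to the torus: the restriction is non-zero, so no sheaf is cuspidal, and the sheaf is recovered from complexes induced from the torus. The restriction used in [SS3], which is handled by Braden's theorem, kills some character sheaves already for $Y=SL_2$. We instead restrict along horocycles. Then again no character sheaf is cuspidal (Corollary 3.4), and each one is recovered from complexes induced from the torus, by an exact identity in a Grothendieck group (Proposition 3.5). Applying induction to the diagonal of $Y\times Y$, we use this identity to reconstruct the class of a character sheaf from its characteristic function. For the triangularity, the point is that the local systems coming from the Lang map annihilate suitable character sheaves as complexes, and not only as functions.

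The use of the Springer sheaf in Corollary 3.4 is due to Mirkovi\'c and Vilonen [MV]. Proposition 3.5 is a numerical counterpart of the description of the unit object for character sheaves on $G$ in [C], [BITV]. The combination of the diagonal with a K\"unneth formula is suggested by the theory of categorical traces [BN], [AGKRRV], [E]. We use no result from these last five papers.

\bigskip
\begin{center}{\sc Table of Contents}\end{center}
\medskip
0. Preliminaries on perverse sheaves\par
1. Definition of character sheaves\par
2. Induction\par
3. Restriction\par
4. Characteristic functions of character sheaves\par
5. Cells and spherical functions

\section{Preliminaries on perverse sheaves}

\para
Varieties are over an algebraic closure of $\Fq$, and $\DD X=D^b_c(X,\Ql)$. A \emph{constituent} of $K\in\DD X$ is a simple subquotient of some ${}^pH^iK$. The word \emph{summand} means direct summand up to shift. For a subvariety $Z$, we write $\delta_Z$ for the constant sheaf on $Z$ extended by zero. We use the following facts from [BBD].

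\fact{0.1.1} If $\Phi$ is a triangulated functor, each constituent of $\Phi K$ is a constituent of $\Phi A$ for some constituent $A$ of $K$.

\fact{0.1.2} If $f$ is smooth and surjective, with connected fibres of dimension $d$, then $f^*[d]$ is $t$-exact. It is fully faithful on perverse sheaves and preserves simplicity.

\fact{0.1.3} An external product of simple perverse sheaves is simple, and it determines the two factors.

\fact{0.1.4} Let $A$ be a simple perverse sheaf of \emph{finite monodromy}, that is, the intersection complex of a local system with finite monodromy. If $f$ is proper, each constituent of $f_!A$ is a summand of $f_!A$.

\para
Let $S$ be a connected linear algebraic group, with an action $a:S\times X\to X$. For $E\in\DD S$ and $K\in\DD X$, put $E*K=a_!(E\boxtimes K)$. A \emph{multiplicative} local system on $S$ is the rank one local system attached to a character of the kernel of a finite \'etale central isogeny $\wt S\to S$, with $\wt S$ connected. On a torus these are the Kummer local systems.

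For a multiplicative $\CE$, we say that $K$ is $(S,\CE)$-\emph{equivariant} if $a^*K\simeq\CE\boxtimes K$. We omit $\CE$ when it is trivial. By base change, this property is preserved by $f_!$ for an equivariant map $f$. By (0.1.2), it passes to the constituents of $K$. Base change also gives the following.

\fact{0.2.1} $\CE*K$ is always $(S,\CE)$-equivariant. If $K$ is $(S,\CE)$-equivariant, then $\CE*K\simeq R\Gamma_c(S,\Ql)\otimes K$, and so $K$ is a summand of $\CE*K$. The same holds for right actions.

\begin{lem}
Assume that $S$ has finitely many orbits on $X$. Then there are finitely many simple $(S,\CE)$-equivariant perverse sheaves on $X$, all of finite monodromy. If $(S',\CE',X')$ is another such triple, any simple $(S\times S',\CE\boxtimes\CE')$-equivariant perverse sheaf on $X\times X'$ is an external product of an $(S,\CE)$-equivariant one and an $(S',\CE')$-equivariant one.
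\end{lem}

\begin{proof}
The sheaves in question are $\wt S$-equivariant. So they correspond to pairs consisting of an orbit and an irreducible representation of the component group of a stabilizer in $\wt S$. This gives the first assertion. An irreducible representation of a product of two finite groups is a tensor product, so in the second assertion we have an external product. The equivariance of its factors follows from (0.1.3).
\end{proof}

\para
Let $X$ be defined over $\Fq$. Consider the Grothendieck group of pairs $(A,\vf)$, where $A$ is perverse and $\vf:F^*A\to A$ is an isomorphism. Tensor it with $\Ql$, and let $\CK(X)$ be the quotient by the relations $[A,c\vf]=c[A,\vf]$.

In a simple pair, either $A$ is simple, or $A$ is a sum of $m>1$ simple sheaves permuted cyclically. In the second case the pair is isomorphic to its twist by a primitive $m$-th root of unity, and its class is zero. Hence, once we fix $\vf_A$ for each $F$-stable simple perverse sheaf $A$, the classes $[A]=[A,\vf_A]$ form a basis of $\CK(X)$.

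For a complex $K$ with an isomorphism $\vf:F^*K\to K$, put $[K,\vf]=\sum_i(-1)^i[{}^pH^iK,\vf]$. This is a linear combination of the classes of the $F$-stable constituents of $K$. The functors $f^*,f_!,\otimes,\boxtimes$ induce linear or bilinear operations on the spaces $\CK$, which satisfy base change and the projection formula. Characteristic functions give a linear map $b\mapsto\chi_b$ from $\CK(X)$ to the functions on $X^F$, compatible with these operations. We write $\chi_A$ for $\chi_{[A]}$. For the projection $\pr:X\times X'\to X'$, the trace formula gives
\begin{equation*}\tag{0.4.1}
\pr_!(b\boxtimes b')=\Bigl(\sum_{x\in X^F}\chi_b(x)\Bigr)b'.
\end{equation*}

Suppose that $S$, its action and $\CE$ are defined over $\Fq$. We normalize $[\CE]$ by $\chi_{\CE}(1)=1$, so that $\chi_\CE$ is a character of $S^F$. Let $A$ be $F$-stable, simple and $(S,\CE)$-equivariant. Then $a^*[A]=[\CE]\boxtimes[A]$, since the two sides are proportional and agree on $\{1\}\times X$. Therefore
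\begin{equation*}\tag{0.4.2}
\chi_A(sx)=\chi_\CE(s)\chi_A(x),\qquad [\CE]*[A]=|S^F|\,[A].
\end{equation*}

\section{Definition of character sheaves}

\para
Let $G$ be a connected reductive group over $\Fq$. Let $B=TU$ be an $F$-stable Borel subgroup, with $T$ an $F$-stable maximal torus and $U$ the unipotent radical. Let $W$ be the Weyl group and $\nu=\dim U$. For a Kummer local system $\CL$ on $T$, we denote by $\CL_B$ its inverse image on $B$, or the extension of it by zero to $G$. We often write $\CL$ for $\CL_B$ when speaking of equivariance.

Let $J$ be a connected linear algebraic group over $\Fq$, with an $F$-stable multiplicative local system $\Psi$, and put $\psi=\chi_\Psi$. Throughout the paper, $Y$ is a $G\times G\times J$-variety over $\Fq$ satisfying the following condition.

\fact{1.1.1} $B\times B\times J$ has finitely many orbits on $Y$.
\smallskip

Unless otherwise stated, $G$ and $B$ act on $Y$ diagonally. A complex on $Y$ is called \emph{invariant} if it is $(G\times J,\Ql\boxtimes\Psi)$-equivariant. Let $\ZC_q(Y)$ be the space of functions $f:Y^F\to\Ql$ such that $f((g,g,j)y)=\psi(j)f(y)$ for all $g\in G^F$ and $j\in J^F$.

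A class function $z$ on $G^F$ acts on $\ZC_q(Y)$ by
\[
(z*f)(y)=\sum_{g\in G^F}z(g)f((g\iv,1)y).
\]
We identify $\pi\in\Irr G^F$ with its character and put $\ZC_q(Y)_\pi=\pi*\ZC_q(Y)$. Then $\ZC_q(Y)=\bigoplus_\pi\ZC_q(Y)_\pi$.

\para
For a $G$-variety $X$, consider the diagram
\[
X\xleftarrow{\ \tau\ }G\times X\xrightarrow{\ \sigma\ }G/B\times X\xrightarrow{\ \rho\ }X,
\]
where $\sigma(g,x)=(gB,gx)$ and $\tau,\rho$ are the projections. Let $P$ be a $B$-equivariant perverse sheaf on $X$, up to shift. There is a unique $\wt P$ such that $\sigma^*\wt P\simeq\tau^*P$, and we put $\Ch P=\rho_!\wt P$.

For $w\in W$ choose a representative $\dot w$, and let $U_w\subset U$ be the subgroup such that $U_w\dot w\to BwB/B$ is an isomorphism. Put $C_w=\{(v\dot w,v\dot w)\mid v\in U_w\}\subset G\times G$. For $X=Y$, the Bruhat decomposition gives the following.

\fact{1.2.1} $\Ch P$ is an iterated extension of the complexes $\delta_{C_w}*P$, $w\in W$.

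\para
Let $\CP_\CL(Y)$ be the set of simple perverse sheaves on $Y$ that are $(B\times B\times J,\CL\boxtimes\CL\iv\boxtimes\Psi)$-equivariant. They are equivariant for the diagonal $B$. Let $\wh Y_\CL$ be the set of constituents of $\Ch P$, for $P\in\CP_\CL(Y)$. For a $W$-orbit $\CO$ of Kummer local systems, put $\wh Y_\CO=\bigcup_{\CL\in\CO}\wh Y_\CL$, and put $\wh Y=\bigcup_\CO\wh Y_\CO$.

The elements of $\wh Y$ are the \emph{character sheaves} on $Y$. A superscript $F$ denotes the subset of $F$-stable elements. By Lemma 0.3 and (0.1.4), each $\wh Y_\CL$ is finite, and each of its elements is a summand of some $\Ch P$. Character sheaves are invariant, so $\chi_A\in\ZC_q(Y)$ for $A\in\wh Y^F$ by (0.4.2).

\para
We give some examples.

(i) Take $Y=G$, with $(g_1,g_2)y=g_1yg_2\iv$, and $J=1$. Then $\ZC_q(G)$ is the space of class functions, and $\wh G$ is the set of Lusztig's character sheaves.

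(ii) Let $H$ be a connected $F$-stable subgroup with finitely many orbits on $G/B$, that is, a spherical subgroup. Let $\Psi_H$ be an $F$-stable multiplicative local system on $H$, with character $\psi_H$. Take $Y=G\times G$, with $G\times G$ acting on the left and $J=H\times H$ acting by $(x_1,x_2)\mapsto(x_1h_1\iv,x_2h_2\iv)$. Put $\Psi=\Psi_H\iv\boxtimes\Psi_H$. The map $(x_1,x_2)\mapsto x_2\iv x_1$ identifies $\ZC_q(Y)$ with the Hecke algebra
\[
\{f:G^F\to\Ql\mid f(hxh')=\psi_H(h)f(x)\psi_H(h')\text{ for }h,h'\in H^F\}.
\]
The subspace $\ZC_q(Y)_\pi$ consists of the spherical functions of $\pi$. Its dimension is $m(\pi)^2$, where $m(\pi)=\dim\Hom_{H^F}(\psi_H,\pi)$. If $H$ is symmetric and $\Psi_H$ is trivial, $\wh Y$ is Ginzburg's set of character sheaves.

(iii) Take $J=1$ and $Y=X_1\times X_2$, where $X_1,X_2$ are spherical $G$-varieties. This covers disconnected subgroups $H$.

(iv) Condition (1.1.1) also holds for $GL(V)\times V$, for a component of a disconnected reductive group, and for an equivariant compactification of $G$.

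\medskip
Let $Y'$ denote $Y$ with $\Psi$ replaced by $\Psi\iv$. Then $Y\times Y'$ is a variety of the same kind for the groups $G\times G$ and $J\times J$.

\begin{lem}
Any character sheaf on $Y\times Y'$ is of the form $A\boxtimes A'$, with $A\in\wh Y$ and $A'\in\wh{Y'}$.
\end{lem}

\begin{proof}
By Lemma 0.3, an element of $\CP_{\CL\boxtimes\CL'}(Y\times Y')$ is of the form $P\boxtimes P'$, with $P\in\CP_\CL(Y)$ and $P'\in\CP_{\CL'}(Y')$. We have $\Ch(P\boxtimes P')\simeq\Ch P\boxtimes\Ch P'$, and (0.1.3) applies.
\end{proof}

\section{Induction}

\para
For $E\in\DD G$ and $K\in\DD Y$, the convolution $E*K$ will always refer to the action of $G\times\{1\}$ on $Y$. We allow parameters. If $Z$ is a variety with trivial $G$-action and $E\in\DD(Z\times G)$, then $E*K\in\DD(Z\times Y)$ is the direct image with compact support of $E\boxtimes K$ under $(z,g,y)\mapsto(z,(g,1)y)$. The group $G$ acts on $Z\times G$ by conjugation, so the construction 1.2 applies to $Z\times G$ and to $Z\times Y$.

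\begin{lem}
Let $Q$ be a $B$-equivariant perverse sheaf on $Z\times G$, up to shift, and let $K\in\DD Y$ be $G$-equivariant. Then $Q*K$ is $B$-equivariant. Each constituent of $(\Ch Q)*K$ is a constituent of $\Ch P$ for some constituent $P$ of $Q*K$.
\end{lem}

\begin{proof}
The map $(z,g,y)\mapsto(z,(g,1)y)$ is $G$-equivariant, which gives the first assertion. Put $M=\wt Q*K$, a complex on $G/B\times Z\times Y$. Then $(\Ch Q)*K\simeq\rho_!M$.

The base change of the convolution map along $\sigma$ is the map $(x,z,g,y)\mapsto(x,z,(g,1)y)$. Its source is mapped to $G/B\times Z\times G\times Y$ by
\[
(x,z,g,y)\mapsto(xB,z,xgx\iv,(x,x)y).
\]
Since $K$ is $G$-equivariant, the inverse image of $\wt Q\boxtimes K$ is $\Ql\boxtimes Q\boxtimes K$. Hence $\sigma^*M\simeq\tau^*(Q*K)$. By (0.1.2), each constituent of $M$ is a shift of $\wt P$ for some constituent $P$ of $Q*K$. The lemma follows from (0.1.1).
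\end{proof}

\begin{prop}
Let $Q\in\CP_\CL(G)$, and let $K\in\DD Y$ be invariant. Then $Q*K$ is $(B\times B\times J,\CL\boxtimes\CL\iv\boxtimes\Psi)$-equivariant. The constituents of $(\Ch Q)*K$ lie in $\wh Y_\CL$.
\end{prop}

\begin{proof}
The complex $Q*K$ is $(B\times\{1\},\CL)$-equivariant and $(J,\Psi)$-equivariant. By Lemma 2.2 it is also equivariant for the diagonal $B$. Since $(b_1,b_2)=(b_1b_2\iv,1)(b_2,b_2)$, we obtain the first assertion. Thus its constituents lie in $\CP_\CL(Y)$, and the second assertion follows from Lemma 2.2.
\end{proof}

\para
Let $Q_0$ be the constant sheaf on $\{(t,b)\mid t\in T,\ b\in tU\}\subset T\times G$. Put
\[
\CS=\Ch Q_0\in\DD(T\times G),\qquad K_\CL=\Ch\CL_B\simeq\pr_!(\CL\otimes\CS)\in\DD G.
\]
Here and below, $\pr$ is the projection along $T$. Thus $K_\CL$ is the complex induced from the torus. A shift of $\CL_B$ belongs to $\CP_\CL(G)$, so Proposition 2.3 applies to $K_\CL*K$.

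The complex $\CS$ is the direct image of the constant sheaf on $\wt G=\{(g,xB)\mid x\iv gx\in B\}$. The image of $\wt G$ in $T\times G$ is the variety of pairs $(t,g)$ such that $t$ is conjugate to the semisimple part of $g$. This variety is finite over $G$. Since $\wt G\to G$ is small [L1], the map from $\wt G$ to its image is small, and it is generically bijective. So $\CS$ is the intersection complex of the image, and it is equivariant for the action of $W$ on $T$.

Let $i:G\to T\times G$ be the map $g\mapsto(1,g)$. Then $i^*\CS$ is the Springer sheaf on the unipotent variety, with Lusztig's action of $W$. We use the following part of the Springer correspondence ([BM], [L2]).

\fact{2.4.1} $i^*\CS[2\nu]$ is a semisimple perverse sheaf. Its isotypic part for the sign character is the skyscraper sheaf at $1$ with stalk $H^{2\nu}(G/B,\Ql)$.

\para
For $w\in W$, let $T_w$ be the torus $T$ with the Frobenius map $wF$, and let $T_w^F$ be its group of rational points. The image of $\wt G$ is stable under $wF\times F$. Hence there is a unique isomorphism $\vf_w:(wF\times F)^*\CS\to\CS$ which is the canonical one on the generic constant sheaf. Put
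\[
s_w=[\CS,\vf_w]\in\CK(T_w\times G),\qquad u_w=i^*s_w\in\CK(G).
\]
On $i^*\CS$, the maps $\vf_w$ are obtained by composing $\vf_1$ with the action of $W$. For a semisimple perverse sheaf $A$, the class $[A,\vf]$ is linear in $\vf$. Since $F$ acts on $H^{2\nu}(G/B,\Ql)$ by $q^\nu$, (2.4.1) gives
\begin{equation*}\tag{2.5.1}
\frac1{q^\nu|W|}\sum_{w\in W}\sgn(w)\,u_w=[\delta_1].
\end{equation*}

The $wF$-stable Kummer local systems correspond bijectively to the characters $\theta$ of $T_w^F$. We denote them by $\CL_\theta$, so that $\chi_{\CL_\theta}=\theta$. Put $r_{w,\theta}=\pr_!([\CL_\theta]\otimes s_w)$. This is the class of $K_{\CL_\theta}$ with a certain Frobenius structure. We define elements of $\CK(G)$ by
\[
\Pi_\CO=\frac1{q^\nu|W|}\sum_{w\in W}\frac{\sgn(w)}{|T_w^F|}\sum_{\theta:\,\CL_\theta\in\CO}r_{w,\theta},
\qquad \Pi=\sum_\CO\Pi_\CO.
\]
The last sum is finite.

\begin{lem}
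$\chi_\Pi$ is the delta function at $1\in G^F$.
\end{lem}

\begin{proof}
We have $\chi_{r_{w,\theta}}(g)=\sum_{t\in T_w^F}\theta(t)\chi_{s_w}(t,g)$. Averaging over $\theta$ gives $\chi_{s_w}(1,g)=\chi_{u_w}(g)$. Now apply (2.5.1).
\end{proof}

\section{Restriction}

\para
For $K\in\DD Y$, we define the restriction along horocycles by $\Res K=\delta_U*K$. We say that a character sheaf $A$ is \emph{cuspidal} for this functor if $\Res A=0$. The next result is the analogue of [SS3, Lemma 5.6].

\begin{prop}
Let $A\in\wh Y_\CO$. Each constituent of $\Res A$ is $(T\times\{1\},\CL')$-equivariant for some $\CL'\in\CO$.
\end{prop}

\begin{proof}
The sheaf $A$ is a summand of $\Ch P$, with $P\in\CP_\CL(Y)$ and $\CL\in\CO$. By (1.2.1), it is enough to consider the constituents of $\Res(\delta_{C_w}*P)$.

Multiplication gives an isomorphism from $(U\times\{1\})\times C_w$ to $D_w=U\dot w\times U_w\dot w$. So $\Res(\delta_{C_w}*P)\simeq\delta_{D_w}*P$. Let $T$ act on $D_w\times Y$ by
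\[
t:(u\dot w,v\dot w,y)\mapsto(tut\iv\dot w,\ v\dot w,\ (\dot w\iv t\dot w,1)y).
\]
The action map $D_w\times Y\to Y$ intertwines this action with that of $T\times\{1\}$ on $Y$, and $\Ql\boxtimes P$ is $(T,w\CL)$-equivariant. Hence $\delta_{D_w}*P$ and its constituents are $(T\times\{1\},w\CL)$-equivariant.
\end{proof}

\begin{cor}
Let $A\in\wh Y_\CO$. Each constituent of $\CS*A$ is of the form $\CL'^{-1}[\dim T]\boxtimes A'$, where $\CL'\in\CO$ and $A'$ is a simple perverse sheaf on $Y$.
\end{cor}

\begin{proof}
Let $e$ be the automorphism $(t,y)\mapsto(t,(t,1)y)$ of $T\times Y$. Since $B=TU$, we have
\begin{equation*}\tag{3.3.1}
Q_0*A\simeq e_!(\Ql\boxtimes\Res A).
\end{equation*}
If $P$ is $(T\times\{1\},\CL')$-equivariant, then $e_!(\Ql\boxtimes P)\simeq\CL'^{-1}\boxtimes P$. So by Proposition 3.2, the constituents of $Q_0*A$ are of the form $\CL'^{-1}[\dim T]\boxtimes P$ with $\CL'\in\CO$. They are $B$-equivariant, hence so is $P$. We have $\Ch(\CL'^{-1}\boxtimes P)\simeq\CL'^{-1}\boxtimes\Ch P$, and the assertion follows from Lemma 2.2.
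\end{proof}

\begin{cor}
No character sheaf is cuspidal for $\Res$. The sets $\wh Y_\CO$ are mutually disjoint.
\end{cor}

\begin{proof}
By (2.4.1), $A=\delta_1*A$ is a summand of $(i^*\CS)*A$, which is the restriction of $\CS*A$ to $\{1\}\times Y$. Thus $\CS*A\ne0$. By Lemma 2.2 and (3.3.1), $\Res A\neq0$. By Corollary 3.3, any constituent of $\CS*A$ determines $\CO$.
\end{proof}

We now recover $A$ from the complexes induced from the torus.

\begin{prop}
Let $A\in\wh Y_\CO^F$. Then $\Pi_\CO*[A]=[A]$ in $\CK(Y)$, and $\Pi_{\CO'}*[A]=0$ for $\CO'\neq\CO$. In particular, $\Pi*[A]=[A]$.
\end{prop}

\begin{proof}
The element $s_w*[A]\in\CK(T_w\times Y)$ is the class of $\CS*A$ with some Frobenius structure. If an external product of simple sheaves is stable under $wF\times F$, both factors are stable. So by Corollary 3.3 we can write
\[
s_w*[A]=\sum_\theta[\CL_\theta\iv]\boxtimes b_{w,\theta},\qquad b_{w,\theta}\in\CK(Y),
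\]
where $b_{w,\theta}=0$ unless $\CL_\theta\in\CO$. Restricting to $\{1\}\times Y$, we get $u_w*[A]=\sum_\theta b_{w,\theta}$.

Next, tensor with $[\CL_\theta]$ and apply $\pr_!$. By (0.4.1) and the orthogonality of the characters of $T_w^F$, we get $r_{w,\theta}*[A]=|T_w^F|\,b_{w,\theta}$. Hence $\Pi_{\CO'}*[A]=0$ for $\CO'\ne\CO$, and
\[
\Pi_\CO*[A]=\frac1{q^\nu|W|}\sum_w\sgn(w)\,u_w*[A].
\]
By (2.5.1), the right hand side is $[A]$.
\end{proof}

\section{Characteristic functions of character sheaves}

The pairs $(T_w,\theta)$ with $\CL_\theta\in\CO$ form one geometric conjugacy class, if there are any. Let $\Irr_\CO$ be the corresponding Lusztig series, that is, the set of irreducible constituents of their Deligne--Lusztig characters. These series form a partition of $\Irr G^F$ by [DL].

\begin{thm}
Let $Y$ be as in 1.1.
\begin{enumerate}
\item The functions $\chi_A$, for $A\in\wh Y^F$, form a basis of $\ZC_q(Y)$.
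\item For each $\CO$, the functions $\chi_A$, for $A\in\wh Y_\CO^F$, form a basis of $\bigoplus_{\pi\in\Irr_\CO}\ZC_q(Y)_\pi$.
\end{enumerate}
\end{thm}

\begin{cor}
In the situation of 1.4 (ii), the characteristic functions of the $F$-stable character sheaves form a basis of the Hecke algebra, and
\[
\sum_{\pi\in\Irr_\CO}m(\pi)^2=|\wh Y_\CO^F|.
\]
If this sum equals $1$, the spherical function of the unique $\pi\in\Irr_\CO$ with $m(\pi)\neq0$ is a multiple of the characteristic function of a simple perverse sheaf.
\end{cor}

For example, let the centre of $G$ be connected, $H=U$, and $\psi_H$ non-degenerate. Then the sum equals $1$ for every non-empty series ([DL, Section 10]), so the last assertion applies to all Bessel functions.

We now prove the theorem. Put $S=G\times J$, with $G$ acting diagonally on $Y$, and $\CE=\Ql\boxtimes\Psi$. Let $\CK^{\rm ch}\subset\CK(Y)$ be the span of the $[A]$, for $A\in\wh Y^F$.

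\para
First we show that the $\chi_A$ span $\ZC_q(Y)$. For $y\in Y^F$, let $K_y$ be the convolution $\CE*\delta_y$ for the action of $S$, with its natural Frobenius structure. It is invariant by (0.2.1). Any $f\in\ZC_q(Y)$ satisfies
\begin{equation*}\tag{4.3.1}
f=|S^F|\iv\sum_{y\in Y^F}f(y)\chi_{K_y}.
\end{equation*}
By Proposition 2.3, $\Pi*[K_y]\in\CK^{\rm ch}$. By Lemma 2.6, its characteristic function is $\chi_{K_y}$. The assertion follows.

\para
Next we show that $b\mapsto\chi_b$ is injective on $\CK^{\rm ch}$. For $\kappa\in\CK(Y\times Y)$ and $b\in\CK(Y)$, put
\[
\kappa(b)=(p_1)_!(\kappa\otimes p_2^*b)\in\CK(Y),
\]
where $p_1,p_2$ are the two projections. Let $\iota:G\to G$ be the inversion. For $x,x'\in\CK(G)$, the substitution $y'\mapsto(g',1)y'$ in the second variable gives
\begin{equation*}\tag{4.4.1}
\bigl((x\boxtimes\iota^*x')*\kappa\bigr)(b)=x*\kappa(x'*b).
\end{equation*}

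Let $\Delta$ be the direct image with compact support of $\CE\boxtimes\Ql$ under the map
\[
S\times Y\to Y\times Y,\qquad(s,y)\mapsto(sy,y).
\]
This map is $S\times S$-equivariant for the action $(s_1,s_2)(s,y)=(s_1ss_2\iv,s_2y)$. So $\Delta$ is $(S\times S,\CE\boxtimes\CE\iv)$-equivariant. In other words, it is an invariant complex on the variety $Y\times Y'$ of Lemma 1.5. By the projection formula, $[\Delta](b)=[\CE]*b$. Put
\[
\kappa=(\Pi\boxtimes\iota^*\Pi)*[\Delta].
\]
By (4.4.1), Proposition 3.5 and (0.4.2), we have
\begin{equation*}\tag{4.4.2}
\kappa(b)=|S^F|\,b\qquad(b\in\CK^{\rm ch}).
\end{equation*}

On the other hand, $\iota^*K_{\CL'}\simeq K_{\CL'^{-1}}$, and $K_\CL\boxtimes K_{\CL'^{-1}}$ is the complex on $G\times G$ induced from $\CL\boxtimes\CL'^{-1}$. Proposition 2.3, applied to $Y\times Y'$, shows that $\kappa$ is a linear combination of classes of $F$-stable character sheaves on $Y\times Y'$. By Lemma 1.5, we get a finite sum
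\[
\kappa=\sum_{A\in\wh Y^F,\ A'\in\wh{Y'}{}^F}c_{A,A'}\,[A]\boxtimes[A'],\qquad c_{A,A'}\in\Ql.
\]
Substitute this in (4.4.2) and use (0.4.1). We obtain
\begin{equation*}\tag{4.4.3}
|S^F|\,b=\sum_{A,A'}c_{A,A'}\Bigl(\sum_{y\in Y^F}\chi_{A'}(y)\chi_b(y)\Bigr)[A]\qquad(b\in\CK^{\rm ch}).
\end{equation*}
Hence $\chi_b=0$ implies $b=0$. Since the $[A]$ are linearly independent in $\CK(Y)$, so are the $\chi_A$. This proves Theorem 4.1 (i).

\para
By (i) and Proposition 3.5, the $\chi_A$ with $A\in\wh Y_\CO^F$ form a basis of $\chi_{\Pi_\CO}*\ZC_q(Y)$. It is known, for all $q$, that $\chi_{r_{w,\theta}}$ is the Deligne--Lusztig character $R_{T_w}(\theta)$ (see [L4] and [Sh, II, Theorem 5.5]). So $\chi_{\Pi_\CO}$ is a linear combination of characters in $\Irr_\CO$. By Lemma 2.6, the sum of the $\chi_{\Pi_\CO}$ is the unit for convolution. Hence $\chi_{\Pi_\CO}$ is the central idempotent attached to $\Irr_\CO$. This proves (ii), and Corollary 4.2 follows from 1.4 (ii).

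\section{Cells and spherical functions}

\para
Let $\CQ$ be the set of simple perverse sheaves on $G$ that are $(B\times B,\CM)$-equivariant for some Kummer local system $\CM$ on $T\times T$. A subset $I\subset\CQ$ is an \emph{ideal} if it contains the constituents of $Q*Q'$ and of $Q'*Q$, for all $Q\in I$ and $Q'\in\CQ$.

Let $I(Q)$ be the smallest ideal containing $Q$. It is finite. Indeed, the left and right local systems of an element of $\CQ$ determine each other up to $W$, and one of them is kept under convolution. We write $Q'\le Q$ if $Q'\in I(Q)$. The equivalence classes of this preorder are the \emph{two-sided cells}. For trivial $\CM$, they are the cells of Kazhdan and Lusztig.

Let $I$ be an ideal. We make the following definitions.
\begin{enumerate}
\item $\wh G_I$ is the set of constituents of $\Ch Q$, for $Q\in I\cap\CP_\CL(G)$ and any $\CL$.
\item $V_I$ is the span of the $\chi_E$, for $E\in\wh G_I^F$.
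\item $\wh Y_{I}$ is the set of constituents of $E*K$, for $E\in\wh G_I$ and $K\in\DD Y$ invariant.
\item $\DD_I$ is the smallest triangulated subcategory of $\DD G$, closed under summands, which contains $N*Q$ for all $N\in\DD(G\times G)$ and $Q\in I$. Here we use the action of $G\times G$ on $G$.
\end{enumerate}
By Proposition 2.3, $\wh Y_I\subset\wh Y$. For $Y=G$, the set in (iii) contains $\wh G_I$, as we see by taking $K=\delta_1$. The category $\DD_I$ is stable under convolution with $\DD(G\times G)$. By (1.2.1), it contains $\wh G_I$.

\begin{lem}
Let $I,I'$ be ideals and let $K\in\DD_I$.
\begin{enumerate}
\item If $K$ is $(B\times B,\CM)$-equivariant, its constituents lie in $I$.
\item If $K$ is invariant and $E\in\wh G_{I'}$, the constituents of $E*K$ lie in $\wh G_{I\cap I'}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By (0.2.1), it is enough to show that the constituents of $\CM_{B\times B}*K$ lie in $I$ for every $K\in\DD_I$. For this we may assume that $K=N*Q$, where $Q\in I$ is $(B\times B,\CM')$-equivariant. By (0.2.1) again, $\CM_{B\times B}*K$ is a summand of $N'*Q$, where $N'=\CM_{B\times B}*N*\CM'_{B\times B}$. By Lemma 0.3, the constituents of $N'$ are of the form $Q_1\boxtimes Q_2$, with $Q_1,Q_2\in\CQ$. Now $(Q_1\boxtimes Q_2)*Q\simeq Q_1*Q*\iota^*Q_2$ has its constituents in $I$, and (i) follows from (0.1.1).

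(ii) The sheaf $E$ is a summand of $\Ch Q$, with $Q\in I'\cap\CP_\CL(G)$. The complex $Q*K$ lies both in $\DD_I$ and in $\DD_{I'}$. By Proposition 2.3 and (i), its constituents lie in $I\cap I'\cap\CP_\CL(G)$. Now apply Lemma 2.2.
\end{proof}

\para
By Lemma 5.2 (ii), $V_I*V_{I'}\subset V_{I\cap I'}$. By Theorem 4.1 for $Y=G$, the space $V_\CQ$ consists of all class functions. Hence $V_I$ is an ideal of the convolution algebra of class functions. So it is spanned by a subset $\Sigma_I$ of $\Irr G^F$, and
\begin{equation*}\tag{5.3.1}
\Sigma_{I\cap I'}=\Sigma_I\cap\Sigma_{I'},\qquad\Sigma_I=\bigcup_{Q\in I}\Sigma_{I(Q)}.
\end{equation*}
Therefore, for each $\pi$, there is a smallest ideal $I$ with $\pi\in\Sigma_I$, and this ideal is generated by a single two-sided cell. We denote this cell by $\Bc_\pi$. It does not depend on $Y$.

\begin{thm}
For any ideal $I$, the functions $\chi_A$, for $A\in\wh Y_I^F$, form a basis of $\bigoplus_{\pi\in\Sigma_I}\ZC_q(Y)_\pi$.
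\end{thm}

\begin{cor}
Each $A\in\wh Y$ determines a two-sided cell $\Bc_A$, such that $A\in\wh Y_I$ if and only if $\Bc_A\subset I$. If $A$ is $F$-stable, then
\[
\chi_A\in\bigoplus_{\Bc_\pi\le\Bc_A}\ZC_q(Y)_\pi.
\]
For each cell $\Bc$, the projections of the $\chi_A$ with $\Bc_A=\Bc$ form a basis of $\bigoplus_{\Bc_\pi=\Bc}\ZC_q(Y)_\pi$. In particular, in the situation of 1.4 (ii),
\[
\sum_{\Bc_\pi=\Bc}m(\pi)^2=\sharp\{A\in\wh Y^F\mid\Bc_A=\Bc\}.
\]
\end{cor}

\begin{proof}
The sets $\wh Y_I$ do not depend on $F$. So, to define $\Bc_A$, we may replace $F$ by a power that fixes $A$. By Theorems 4.1 and 5.4, $A\in\wh Y_I$ if and only if $\chi_A\in\bigoplus_{\pi\in\Sigma_I}\ZC_q(Y)_\pi$. By (5.3.1), the ideals with this property are closed under finite intersections, and $\CQ$ is one of them.

Since $\wh Y_I=\bigcup_{Q\in I}\wh Y_{I(Q)}$, there is a smallest such ideal, and it is generated by one cell. The other assertions follow from Theorem 5.4, applied to the ideal generated by $\Bc$ and to the complement of $\Bc$ in it.
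\end{proof}

\rem
Assume that the centre of $G$ is connected. By [L3, Section 16] and Shoji's theorem on almost characters [Sh], the fibres of $\pi\mapsto\Bc_\pi$ are Lusztig's families of characters. This identification is not used in our proofs.

For $GL_n$ and $U_n$, each family is a single character. Suppose moreover that all $m(\pi)$ are at most $1$, and identify $\Ql$ with $\mathbf C$. Then Corollary 5.5 shows that the spherical functions are obtained, up to scalars, by applying the Gram--Schmidt process to the $\chi_A$, in any order refining the order of the cells.

\para
It remains to prove Theorem 5.4. The Lang map $\lambda(h)=h\iv F(h)$ is a Galois covering of $G$, whose group $G^F$ acts by left multiplication. For $\pi\in\Irr G^F$, put $\CE_\pi=\Hom_{G^F}(\pi,\lambda_!\Ql)$. This local system has a natural Frobenius structure, and it is invariant under the maps $g\mapsto zgF(z)\iv$, $z\in G$.

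For $g=h\iv F(h)\in G^F$, the Frobenius map acts on $\lambda\iv(g)$ through the conjugacy class of $F(h)h\iv\in G^F$. As is well known, $h\iv F(h)\mapsto F(h)h\iv$ induces a permutation of the conjugacy classes of $G^F$. Hence we have the following.

\fact{5.7.1} The characteristic functions of the $\CE_\pi$ form a basis of the class functions on $G^F$. The same holds for the local systems $\iota^*\CE_\pi^\vee$.
\smallskip

Let $\Xi_I$ be the set of $\pi\in\Irr G^F$ such that $\CE_\pi*Q=0$ for all $Q\in I$.

\begin{lem}
If $\pi\in\Xi_I$ and $A\in\wh Y_I$, then $\CE_\pi*A=0$.
\end{lem}

\begin{proof}
By Lemma 2.2, $A$ is a constituent of $\Ch P$, where $P$ is a constituent of $Q*K$, with $Q\in I\cap\CP_\CL(G)$ and $K$ invariant. By Proposition 2.3, $P\in\CP_\CL(Y)$, so $A$ is a summand of $\Ch P$. By (0.2.1), $Q*K$ is a summand of $Q*\CL_B*K$. Hence $P$ is a constituent of $Q*P'$ for some constituent $P'$ of $\CL_B*K$, and $P'\in\CP_\CL(Y)$.

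First we show that $\CE_\pi*P=0$. Consider the factorization
\[
G\times Y\xrightarrow{\ \varpi\ }G\times^BY\xrightarrow{\ \mu\ }Y
\]
of the action of $G\times\{1\}$. The map $\mu$ is proper. We have $Q\boxtimes P'\simeq\varpi^*M$, where $M$ is a shift of a simple perverse sheaf of finite monodromy.

The cohomology sheaves of $\varpi_!\Ql$ are constant, so $Q*P'$ is an iterated extension of shifts of $\mu_!M$. Thus $P$ is a constituent of $\mu_!M$, and by (0.1.4) it is a summand. For the left action of $G$ on $G\times^BY$, we have
\[
\varpi^*(\CE_\pi*M)\simeq(\CE_\pi*Q)\boxtimes P'=0.
\]
Hence $\CE_\pi*\mu_!M=0$, and so $\CE_\pi*P=0$.

Now $\CE_\pi*\Ch P\simeq\rho_!(\CE_\pi*\wt P)$, where $G/B$ is regarded as a parameter. The restriction of $\CE_\pi*\wt P$ to $\{xB\}\times Y$ is $\CE_\pi*(x,x)_*P$. Choose $z$ with $F(z)=x$. By the invariance of $\CE_\pi$ in 5.7, this complex is isomorphic to $(z,x)_*(\CE_\pi*P)=0$. Thus $\CE_\pi*\Ch P=0$, and the lemma follows.
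\end{proof}

\begin{lem}
If $\pi\notin\Xi_I$, the characteristic function of $\iota^*\CE_\pi^\vee$ belongs to $V_I$.
\end{lem}

\begin{proof}
Put $\CE'_\pi=\iota^*\CE_\pi$. Choose $Q\in I$ and $x\in G$ such that the stalk of $\CE_\pi*Q$ at $x$ is non-zero. This stalk is $R\Gamma_c(G,\CE'_\pi\otimes M)$, where $M$ is the inverse image of $Q$ under $g\mapsto gx$.

Let $G$ act on itself by $z\bullet g=F(z)gz\iv$, and let $\bar M$ be the convolution $\delta_G*M$ for this action. Then $\bar M\in\DD_I$. We compute $\bar M$. Put $\lambda'=\iota\circ\lambda$, so that $\lambda'(hz\iv)=z\bullet\lambda'(h)$. The substitution $(z,g)=(h'^{-1}h,\lambda'(h))$ identifies the map $(z,g)\mapsto(g,z\bullet g)$ with the covering
\[
\lambda'\times\lambda':G^F\backslash(G\times G)\to G\times G,
\]
where $G^F$ acts diagonally. The direct image of the constant sheaf under this covering is $\bigoplus_{\pi'}\CE'_{\pi'}\boxtimes(\CE'_{\pi'})^\vee$. By the projection formula,
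\[
\bar M\simeq\bigoplus_{\pi'\in\Irr G^F}R\Gamma_c(G,\CE'_{\pi'}\otimes M)\otimes(\CE'_{\pi'})^\vee.
\]
Hence $(\CE'_\pi)^\vee$ is a summand of $\bar M$, and it belongs to $\DD_I$.

Let $K$ be the convolution $\delta_G*(\CE'_\pi)^\vee$ for the conjugation action. It is invariant and lies in $\DD_I$. By (5.7.1), $\chi_K$ is $|G^F|$ times the characteristic function of $(\CE'_\pi)^\vee$. Now $\Pi$ is a linear combination of classes of elements of $\wh G_\CQ$. So by Lemma 5.2 (ii), $\Pi*[K]$ is a linear combination of the $[E]$, for $E\in\wh G_I^F$. By Lemma 2.6, $\chi_K\in V_I$.
\end{proof}

\para
We prove Theorem 5.4. Let $V$ be the span of the characteristic functions of the $\CE_\pi$, for $\pi\in\Xi_I$. By (5.7.1), $\dim V=|\Xi_I|$. By Lemma 5.8 for $Y=G$, we have $V*V_I=0$. So $V$ is contained in the span of the characters outside $\Sigma_I$.

By Lemma 5.9 and (5.7.1), $|\Sigma_I|=\dim V_I\ge|\Irr G^F|-|\Xi_I|$. Hence $V$ is exactly the span of the characters outside $\Sigma_I$. Lemma 5.8 for $Y$ now gives $\pi*\chi_A=0$ for all $\pi\notin\Sigma_I$ and $A\in\wh Y_I^F$. That is,
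\[
\chi_A\in\bigoplus_{\pi\in\Sigma_I}\ZC_q(Y)_\pi\qquad(A\in\wh Y_I^F).
\]

Conversely, by (4.3.1), this direct sum is spanned by the functions $\chi_E*\chi_{K_y}$, for $E\in\wh G_I^F$ and $y\in Y^F$. By the definition of $\wh Y_I$, each of them is a linear combination of the $\chi_A$, for $A\in\wh Y_I^F$. These $\chi_A$ are linearly independent by Theorem 4.1. The theorem is proved.

\end{document}
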